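\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|||#1|||}
\newcommand{\ini}{{\rm in}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\su}{\mathsf u}
\newcommand{\sU}{\mathsf U}

\begin{document}

\title[Quasineutral limit through the breaking time]{Quasineutral limit of the cold ion Euler--Poisson equation: optimal rates and passage through the breaking time}
\author{Claude}
\date{Autonomous unpublished manuscript}

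\begin{abstract}
We study the pressureless Euler--Poisson equation for ions as the squared Debye length $\e$ tends to zero. In any dimension and for any $s>d/2+1$, we prove convergence to the isothermal Euler equation in $H^s$, without loss of derivatives, on compact subintervals of the Euler lifespan $[0,T)$. The error in $H^r$ is $O(\e^{\min\{1,(s-r)/3\}})$, and this exponent is optimal. In one dimension, if the Euler solution forms a nondegenerate shock at time $T$, we prove that the Euler--Poisson solution stays smooth beyond $T$ and that the uniform error on the closed interval $[0,T]$ is exactly of order $\e^{1/7}$. Near the breaking point the rescaled solution converges to a universal solution of the KdV and Painlev\'e $P_I^2$ equations, as predicted by Dubrovin's conjecture.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns cold ions in a background of Boltzmann electrons, described on $\R^d$, $d\ge1$, by
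\begin{equation}\label{EP}
(EP)\qquad
\begin{cases}
\p_tn+\dv(nu)=0,\\
\p_tu+u\cdot\nabla u=-\nabla\phi,\\
\e\Delta\phi=e^\phi-n.
\end{cases}
\end{equation}
The unknowns are the ion density $n$, the velocity $u$ and the potential $\phi$, and $\e\in(0,1]$ is the squared Debye length. For $\e=0$ we have $n=e^\phi$, and $U=(\phi,u)$ solves the isothermal Euler equation
\begin{equation}\label{EQ}
(EQ)\qquad
\begin{cases}
\p_t\phi+u\cdot\nabla\phi+\dv u=0,\\
\p_tu+u\cdot\nabla u+\nabla\phi=0.
\end{cases}
\end{equation}
We fix a smooth bounded background $\tilde U(x)$ with $\nabla\tilde U\in H^\infty$. For $d=1$ this allows different states at $\pm\infty$. The following result is classical \cite{Kato,KP,Majda}.

\begin{theorem}\label{thm0}
Let $s>d/2+1$ and $U_\ini\in\tilde U+H^s$. Then \eqref{EQ} has a unique maximal solution $U^0\in\tilde U+C([0,T);H^s)$. For $T'<T$, the solution map is continuous from an $H^s$ neighborhood of $U_\ini$ to $\tilde U+C([0,T'];H^s)$. For $k\ge s-1$ one has $\|\nabla U^0(t)\|_{H^k}\le C\|\nabla U_\ini\|_{H^k}$ on $[0,T']$, where $C$ depends only on $d$, $k$, $T'$ and $\sup_{[0,T']}\|U^0\|_{W^{1,\infty}}$.
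\end{theorem}

\begin{remark}\label{rem}
For fixed $\e>0$, the map $n\mapsto\nabla\phi$ gains one derivative, so \eqref{EP} is a pair of transport equations coupled by lower order terms. The usual iteration, bounded for $(n,u)$ in $H^{s-1}\times H^s$ and contracting in $H^{s-2}\times H^{s-1}$, gives a unique maximal solution $U^\e\in\tilde U+C([0,T^\e);H^{s+1}\times H^s)$ with $n^\e>0$. It can be continued as long as this norm is bounded. See \cite[Theorem 1]{LLS} for constant background and $d\le3$. The elliptic estimates needed in general are those of Section~\ref{s:ell}.
\end{remark}

Write $n^0=e^{\phi^0}$. Pu and Guo \cite{PG} proved that, for $d\le3$ and sufficiently smooth data, $\liminf T^\e\ge T$ and the error on $[0,T']$, $T'<T$, is $O(\e)$ in a Sobolev space of lower order. Our first result needs only the regularity of Theorem \ref{thm0} and determines the rate in every norm.

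\begin{theorem}\label{thm1}
Let $d\ge1$, $s>d/2+1$, let $U^0$ be as in Theorem \ref{thm0}, and let $T'<T$.

{\rm(i)} Suppose that the quantity
\[
\|(1-\e\Delta)^{-1/2}(n^\e-n^0)\|_{H^s}+\|u^\e-u^0\|_{H^s}
\]
tends to zero at $t=0$ as $\e\to0$. Then $T^\e>T'$ for small $\e$, and this quantity tends to zero uniformly on $[0,T']$, as does $\|\phi^\e-\phi^0\|_{H^s}+\sqrt\e\|\nabla\phi^\e\|_{H^s}$.

{\rm(ii)} If $(n^\e,u^\e)=(n^0,u^0)$ at $t=0$, then for small $\e$
\begin{equation}\label{rate}
\sup_{[0,T']}\|U^\e-U^0\|_{H^r}\le C\e^{\min\{1,(s-r)/3\}},\qquad0\le r\le s.
\end{equation}
The same bound holds for $n^\e-n^0$ when $0\le r\le s-1$.

{\rm(iii)} The exponent is optimal. Unless $\nabla\phi^0\equiv0$ on $[0,T']$, the $L^2$ errors of $n$ and $\phi$ are not both $o(\e)$. Moreover, for $\tilde U=0$ there is an $\e$-dependent family of common data, bounded in $H^s$, for which both solutions exist on $[0,1]$ and $\sup_{[0,1]}\|u^\e-u^0\|_{H^r}\ge c\,\e^{(s-r)/3}$ for $0\le r\le s$.
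\end{theorem}

Our second result removes the restriction $T'<T$. Let $d=1$, and let $U_\ini$ be smooth and constant near $+\infty$ and near $-\infty$. Define the characteristics by $\p_tX=u^0(t,X)+1$, $X(0,\xi)=\xi$, and put $J=\p_\xi X$. We assume that the first singularity is a nondegenerate shock:
\begin{itemize}
\item[(ND)] $T<\infty$, the map $X$ extends smoothly to $[0,T]\times\R$, and $J$ vanishes at exactly one point $(T,\xi_*)$, at which $\p_\xi^2J>0$.
\end{itemize}
The other characteristic family is covered by reflection. For a simple wave, where $u_\ini-\phi_\ini$ is constant, we have $J=1+tu_\ini'$. Then (ND) says that $u_\ini'$ attains a negative minimum at a single nondegenerate point. For shock formation near simple waves see \cite{ACG1}.

Under (ND), $U^0$ is continuous on $[0,T]\times\R$, and we shall see that $\p_tJ(T,\xi_*)<0$. Let $x_*=X(T,\xi_*)$, let $(n_*,u_*)$ be the value of $(n^0,u^0)$ at $(T,x_*)$, and set
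\[
\mu=(\e/n_*)^{1/7},\qquad\beta=\frac{\p_\xi^2J}{6|\p_tJ|^3}(T,\xi_*).
\]
We use the inner variables $(\sigma,y)$ given by
\begin{equation}\label{inner}
t=T+\mu^2\sigma,\qquad x=x_*+(u_*+1)\mu^2\sigma+\mu^3y.
\end{equation}
For $\sigma<0$, let $\cB(\sigma,y)$ be the real root of $y=\sigma\cB-\beta\cB^3$.

\begin{theorem}\label{thm2}
Assume {\rm(ND)}, and let $(n^\e,u^\e)=(n^0,u^0)$ at $t=0$.

{\rm(i)} The solution of \eqref{EP} outlives that of \eqref{EQ}: $(T^\e-T)/\e^{2/7}\to+\infty$ as $\e\to0$.

{\rm(ii)} There are $c,C>0$ such that, for small $\e$,
\[
c\,\e^{1/7}\le\sup_{[0,T]\times\R}\big(|n^\e-n^0|+|u^\e-u^0|+|\phi^\e-\phi^0|\big)\le C\e^{1/7}.
\]

{\rm(iii)} Each of $\mu^{-1}\ln(n^\e/n_*)$, $\mu^{-1}(u^\e-u_*)$ and $\mu^{-1}(\phi^\e-\ln n_*)$ converges, locally uniformly in $(\sigma,y)\in\R^2$, to the unique solution $\cV$ of
\begin{equation}\label{KdV}
\cV_\sigma+\cV\cV_y+\tfrac12\cV_{yyy}=0
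\end{equation}
with $\cV_y\in L^\infty_{\rm loc}(\R;H^\infty)$ and $\|\cV-\cB\|_{H^2}=O(|\sigma|^{-9/4})$ as $\sigma\to-\infty$. This function is a real, pole-free solution of the Painlev\'e $P_I^2$ equation
\begin{equation}\label{PI2}
y=\sigma\cV-\beta\big(\cV^3+\tfrac32\cV_y^2+3\cV\cV_{yy}+\tfrac9{10}\cV_{yyyy}\big).
\end{equation}
\end{theorem}

The profile depends on the data only through $\beta$, which can be scaled out. We do not treat breaking in higher dimensions or degenerate shocks, and we do not decide whether $\liminf T^\e>T$. Smooth solutions of \eqref{EP} can blow up in finite time \cite{BCK}.

We now describe earlier work. With ion pressure, the quasineutral limit was proved by Cordier and Grenier \cite{CG}, and in a half-space by G\'erard-Varet, Han-Kwan and Rousset \cite{GHR}. Wang and Yu \cite{WY} recently obtained expansions of any order around smooth expanding waves, for warm ions and $s\ge5$. For cold ions, besides \cite{PG}, Lannes, Linares and Saut \cite{LLS} proved uniform bounds in the long wave regime for $s>d/2+1$, and the KdV limit for small amplitude waves is justified in \cite{GP}. The norms in \cite{LLS,PG} control $n$ and $\sqrt\e\nabla u$ in $H^s$. Ours is one derivative weaker below the Debye scale, so it covers data with $u_\ini\notin H^{s+1}$ and densities $n^\e$ that are not Lipschitz. These quasineutral limit theorems all stop before the limit solution breaks.

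The special solution of \eqref{KdV} describing wave breaking goes back to Gurevich and Pitaevskii \cite{GuP}, and Suleimanov \cite{Sul} found its relation to \eqref{PI2}. Dubrovin \cite{Dub} conjectured that it governs generic Hamiltonian perturbations of hyperbolic equations at the gradient catastrophe; see \cite{DGKM} for systems. Claeys and Vanlessen \cite{CV} constructed a pole-free solution of \eqref{PI2}, and Claeys and Grava \cite{ClG} proved the conjecture for KdV itself by Riemann--Hilbert methods. We know of no earlier proof for a system such as \eqref{EP}, for which those methods are not available. The viscous analogue of Theorem \ref{thm2}, up to time $T$, is due to Chaturvedi and Graham \cite{ChG} and to Anderson, Chaturvedi and Graham \cite{ACG2}. Our splitting into an outer and an inner region follows the same matched asymptotics.

Section 2 proves Theorem \ref{thm1}. We eliminate $n$ and estimate $u$, $\phi$ and $\sqrt\e\nabla\phi$ at a single level. An energy of this type appears in \cite{PG,WY}. The new point is that, by the identity \eqref{id}, it closes by itself, with a growth rate linear in $\nabla U$. We combine it with a Bona--Smith regularization \cite{BS} at frequency $\e^{-1/3}$. Section 3 proves Theorem \ref{thm2}. As $t\to T$ the stability estimate loses a fixed power of $T-t$, which we compensate by an approximate solution of high order, in the spirit of Grenier \cite{Gre}. This reaches $T-t\sim\e^{2/7}$. From there, compactness and the conservation laws of KdV carry the solution across $T$.

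We write $\|\cdot\|$ for the $L^2$ norm, $\Lambda=(1-\Delta)^{1/2}$ and $\langle y\rangle=(1+y^2)^{1/2}$. Repeated indices are summed. We set $\|f\|_{r,\pm}=\|(1-\e\Delta)^{\pm1/2}f\|_{H^r}$ and
\[
\tn{(\psi,v)}_r=\|\psi\|_{r,+}+\|v\|_{H^r},\qquad\tn{(F,g)}_r^*=\|F\|_{r,-}+\|g\|_{H^r}.
\]
The inequalities $\sqrt\e\|f\|_{r,-}\le\|f\|_{H^{r-1}}\le\|f\|_{r,-}\le\|f\|_{H^r}$ are used without comment.

\section{Proof of Theorem \ref{thm1}}

In Sections \ref{s:ell} and \ref{s:lin} we allow $0\le\e\le1$, and $s>d/2+1$. The bound
\begin{equation}\label{B}
\|U\|_{L^\infty}+\tn{\nabla U}_{s-1}\le B
\end{equation}
is the standing hypothesis, and constants depend only on $d$, $s$ and $B$. We write $m=e^\phi$, $\cM=m-\e\Delta$ and $D_t=\p_t+u\cdot\nabla$.

\subsection{Elliptic estimates}\label{s:ell}

\begin{lemma}\label{lem:ell}
If $\|\phi\|_{L^\infty}+\|\nabla\phi\|_{H^{s-1}}\le B$, then $\|\cM^{-1}f\|_{r,+}\le C\|f\|_{r,-}$ for $|r|\le s$.
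\end{lemma}

\begin{proof}
The case $r=0$ is the Lax--Milgram lemma. For $0<r\le s$, the function $\theta=\cM^{-1}f$ satisfies $\cM\Lambda^r\theta=\Lambda^rf-[\Lambda^r,m]\theta$. By \eqref{A3}, $\|\theta\|_{r,+}\le C\|f\|_{r,-}+C\|\theta\|_{H^{r-1}}$, and we conclude by induction on $\lceil r\rceil$. Negative $r$ follows by duality, since $\cM$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:poi}
Let $\phi^a$ satisfy the hypothesis of Lemma \ref{lem:ell}, and put $F=n-e^{\phi^a}+\e\Delta\phi^a$. If $\|F\|_{s,-}\le c(B)$, then the Poisson equation has a unique solution $\phi=\phi^a+\psi$ with $\|\psi\|_{s,+}<\infty$, and $\|\psi\|_{r,+}\le C\|F\|_{r,-}$ for $0\le r\le s$.
\end{lemma}

\begin{proof}
The equation reads $\psi=(e^{\phi^a}-\e\Delta)^{-1}\big(F-e^{\phi^a}(e^\psi-1-\psi)\big)$. By Lemma \ref{lem:ell}, the right side is a contraction of a small ball for $\|\cdot\|_{s,+}$. On this ball $\|e^\psi-1-\psi\|_{H^r}\le C\|\psi\|_{H^s}\|\psi\|_{H^r}$, and this term can be absorbed. Uniqueness follows from the monotonicity of the exponential.
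\end{proof}

\subsection{Estimates of order $r$}\label{s:lin}

For $V=(\psi,v)$ define
\[
\cL_UV=\Big(m(D_t\psi+\dv v)-\e\big(\p_t\Delta\psi+\dv(u\Delta\psi)\big),\ D_tv+\nabla\psi\Big).
\]
Substituting $n=e^\phi-\e\Delta\phi$ turns \eqref{EP} into $\cL_UU=0$. Direct computation gives
\begin{equation}\label{id}
\begin{gathered}
\p_t\Delta\psi+\dv(u\Delta\psi)=\dv(D_t\nabla\psi)+Q\psi,\\
Q\psi:=\Delta\psi\,\dv u-\p_iu_j\,\p_i\p_j\psi=\p_j\big(\p_j\psi\,\dv u-\p_i\psi\,\p_iu_j\big).
\end{gathered}
\end{equation}
Since $D_t\nabla\psi=\nabla D_t\psi-\p_j\psi\nabla u_j$, the first component $F$ of $\cL_UV$ satisfies
\begin{equation}\label{Dt}
\cM D_t\psi=F+\e Q\psi-m\dv v-\e\dv(\p_j\psi\nabla u_j).
\end{equation}
Let $U$ solve \eqref{EP} and satisfy \eqref{B}, and put $A=\tn{\nabla U}_{s-1}$ and $G=D_t\phi+\dv u$. Using \eqref{Dt} with $V=U$ and $F=0$, together with Lemmas \ref{lem:ell} and \ref{lem:A}, we get
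\begin{equation}\label{G}
\|D_t\phi\|_{H^k}+\|G\|_{H^k}\le C\tn{\nabla U}_k,\qquad k=s-1,\ s.
\end{equation}

\begin{proposition}\label{prop:lin}
Let $U$ solve \eqref{EP} and satisfy \eqref{B} on $[0,t]$. For $0\le r\le s$ and $V$ continuous in the norm $\tn{\cdot}_r$,
\[
\tn{V(t)}_r\le Ce^{C\int_0^tA}\Big(\tn{V(0)}_r+\int_0^t\tn{\cL_UV}_r^*\Big).
\]
\end{proposition}

\begin{proof}
Write $\cL_UV=(F,g)$. We first note that
\begin{equation}\label{Q}
\e\|Q\psi\|_{r,-}\le CA\|\psi\|_{r,+}.
\end{equation}
For $r=0$ this follows from the divergence form of $Q$. For $r=s$ it follows from $\e\|Q\psi\|_{s,-}\le\sqrt\e\|Q\psi\|_{H^{s-1}}$ and \eqref{A1}. The other cases follow by interpolation.

Next apply Lemma \ref{lem:ell} to \eqref{Dt} at order $r-1$. Estimating $\sqrt\e\,\p_j\psi\nabla u_j$ in $H^{\max\{r-1,0\}}$ by \eqref{A1}, we obtain
\begin{equation}\label{Dt2}
\|D_t\psi+\dv v\|_{H^{r-1}}\le C\big(\|F\|_{r,-}+\tn V_r\big).
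\end{equation}
By \eqref{id}, the functions $\psi_r=\Lambda^r\psi$ and $v_r=\Lambda^rv$ satisfy
\[
m(D_t\psi_r+\dv v_r)-\e\dv(D_t\nabla\psi_r)=F_r,\qquad D_tv_r+\nabla\psi_r=g_r,
\]
where $g_r=\Lambda^rg-[\Lambda^r,u_j]\p_jv$ and
\[
F_r=\Lambda^r(F+\e Q\psi)-[\Lambda^r,m](D_t\psi+\dv v)-m[\Lambda^r,u_j]\p_j\psi+\e\dv\big([\Lambda^r,u_j]\p_j\nabla\psi\big).
\]
By \eqref{A3}, \eqref{Q}, \eqref{Dt2} and $A\le B$,
\[
\tn{(F_r,g_r)}_0^*\le C\tn{(F,g)}_r^*+CA\tn V_r.
\]
Let $\mathcal N^2=\int m(\psi_r^2+|v_r|^2)+\e|\nabla\psi_r|^2$, so that $\mathcal N\simeq\tn V_r$. Testing the two equations with $\psi_r$ and $mv_r$ gives
\[
\begin{split}
\frac d{dt}\mathcal N^2={}&\int mG(\psi_r^2+|v_r|^2)+\e\int\dv u\,|\nabla\psi_r|^2\\
&+2\int\big(\psi_rv_r\cdot\nabla m+F_r\psi_r+mg_r\cdot v_r\big).
\end{split}
\]
This identity is justified by Friedrichs mollifiers, since $u$ and $m$ are Lipschitz. By \eqref{G}, $\|G\|_{L^\infty}\le CA$. Hence $\mathcal N'\le CA\mathcal N+C\tn{(F,g)}_r^*$, and Gronwall's lemma applies.
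\end{proof}

For an approximate solution $U^a=(\phi^a,u^a)$, put
\[
\mathcal R=\cL_{U^a}U^a,\quad G^a=(\p_t+u^a\cdot\nabla)\phi^a+\dv u^a,\quad A_k^a=\tn{\nabla U^a}_k+\|G^a\|_{H^k}.
\]

\begin{corollary}\label{cor:stab}
Let $U$ solve \eqref{EP}, and let $U$ and $U^a$ satisfy \eqref{B} on $[0,t]$. Put $V=U-U^a$ and $I=\int_0^t(A+A^a_{s-1})$. Then
\begin{align*}
\tn{V(t)}_r&\le Ce^{CI}\Big(\tn{V(0)}_r+\int_0^t\tn{\mathcal R}_r^*\Big),\qquad0\le r\le s-1,\\
\tn{V(t)}_s&\le Ce^{CI}\Big(\tn{V(0)}_s+\int_0^t\big(\tn{\mathcal R}_s^*+A_s^a\tn V_{s-1}\big)\Big).
\end{align*}
If $U$ has one more derivative, then also
\begin{equation}\label{tame}
\tn{\nabla U(t)}_s\le Ce^{C\int_0^tA}\tn{\nabla U(0)}_s.
\end{equation}
\end{corollary}

\begin{proof}
We have
\[
\cL_UV=-\mathcal R-\big((m-e^{\phi^a})G^a+mv\cdot\nabla\phi^a-\e\dv(v\Delta\phi^a),\ v\cdot\nabla u^a\big).
\]
By Lemma \ref{lem:A}, the norm $\tn{\cdot}_r^*$ of the last term is at most $CA^a_{s-1}\tn V_r$ if $r\le s-1$. For $r=s$ it is at most $CA^a_{s-1}\tn V_s+CA^a_s\tn V_{s-1}$. Proposition \ref{prop:lin} and Gronwall's lemma give the first two bounds. Similarly,
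\[
\cL_U\p_iU=-\big(mG\p_i\phi+m\p_iu\cdot\nabla\phi-\e\dv(\p_iu\Delta\phi),\ \p_iu\cdot\nabla u\big).
\]
By \eqref{A4} and \eqref{G}, its norm $\tn{\cdot}_s^*$ is at most $CA\tn{\nabla U}_s$. This gives \eqref{tame}.
\end{proof}

\subsection{End of proof of Theorem \ref{thm1}}

\emph{Parts (i) and (ii).} Let $\delta$ be the value at $t=0$ of the quantity in (i), and put $N=\min\{\e^{-1/3},\delta^{-1/2}\}$, so that $N\to\infty$. Let $U^N$ solve \eqref{EQ} with data $U_\ini^N=\tilde U+\mathbf 1_{|D|\le N}(U_\ini-\tilde U)$. By Theorem \ref{thm0}, $U^N-U^0\to0$ in $C([0,T'];H^s)$. Set
\[
\omega_r=\|U^N_\ini-U_\ini\|_{H^r}+\e\|\nabla U^N_\ini\|_{H^{r+2}}.
\]
Since $\e\le N^{-3}$, we have $\omega_r\le CN^{-\min\{3,s-r\}}$ for $0\le r\le s$. By dominated convergence, $\omega_s+N\omega_{s-1}\to0$.

Take $U^a=U^N$. Then $G^a=0$, $A^a_{s-1}\le C$ and $A_s^a\le CN$. The residual is
\[
\mathcal R=\e\big(\Delta(u^N\cdot\nabla\phi^N+\dv u^N)-\dv(u^N\Delta\phi^N),\ 0\big).
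\]
Write $u^N\Delta\phi^N=\p_j(u^N\p_j\phi^N)-\p_ju^N\p_j\phi^N$. Then \eqref{A4} and Theorem \ref{thm0} give $\tn{\mathcal R}_r^*\le C\e\|\nabla U^N\|_{H^{r+2}}\le C\omega_r$. By Lemma \ref{lem:poi}, $V=U^\e-U^N$ satisfies $\tn{V(0)}_r\le C(\delta+\omega_r)$.

As long as $t\le T'$ and $\tn V_s\le1$, the bound \eqref{B} holds with a fixed $B$. Corollary \ref{cor:stab} then yields
\begin{equation}\label{V}
\tn V_r\le C(\delta+\omega_r)\quad(r\le s-1),\qquad\tn V_s\le C\big(N\delta+\omega_s+N\omega_{s-1}\big)\to0.
\end{equation}
By continuity and Remark \ref{rem}, $T^\e>T'$ and \eqref{V} holds on $[0,T']$. Part (i) follows, because $\sqrt\e\|\nabla\phi^N\|_{H^s}\le C\sqrt\e N\to0$ and
\begin{equation}\label{n}
n^\e-n^0=e^{\phi^\e}-e^{\phi^0}-\e\Delta\phi^\e.
\end{equation}

In (ii) we have $\delta=0$ and $N=\e^{-1/3}$. Corollary \ref{cor:stab} with $\e=0$ gives $\|U^N-U^0\|_{H^r}\le C\omega_r$ for $r\le s-1$. Interpolating between $s-1$ and $s$, we obtain
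\[
\tn V_r+\|U^N-U^0\|_{H^r}\le C\e^{\min\{1,(s-r)/3\}},\qquad0\le r\le s,
\]
which proves \eqref{rate}. For the density use \eqref{n} and $\e\|\Delta\phi^\e\|_{H^r}\le C\omega_r+\sqrt\e\tn V_{r+1}$.

\emph{Part (iii).} If both errors are $o(\e)$, then \eqref{n} gives $\Delta\phi^0=0$, and so $\nabla\phi^0=0$.

For the second claim let $N=\e^{-1/3}$, $n_\ini=1$ and $u_\ini=N^{-s-1}\nabla(\chi(x)\cos Nx_1)$, where $\chi\ne0$ is real and $\hat\chi\in C_c^\infty$. For $\e'\in\{0,\e\}$, let $U^a$ solve the linear system
\[
(1-\e'\Delta)\p_t\phi^a+\dv u^a=0,\qquad\p_tu^a+\nabla\phi^a=0,\qquad U^a(0)=(0,u_\ini).
\]
Then $u^a=\cos(t\Omega_{\e'}(D))u_\ini$ with $\Omega_{\e'}(\xi)=|\xi|(1+\e'|\xi|^2)^{-1/2}$. For $r\ge0$, the norms of $U^a$ in $H^r$ and $W^{r,\infty}$ are $O(N^{r-s})$. The residual
\[
\mathcal R=\big((e^{\phi^a}-1)(\p_t\phi^a+\dv u^a)+e^{\phi^a}u^a\cdot\nabla\phi^a-\e'\dv(u^a\Delta\phi^a),\ u^a\cdot\nabla u^a\big)
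\]
is $O(N^{1-s}N^{r-s})$ in $H^r$. Also $A^a_{s-1}\le C$ and $A^a_s\le CN$. As above, Corollary \ref{cor:stab} shows that $U^{\e'}$ exists on $[0,1]$ and that $\|U^{\e'}-U^a\|_{H^r}\le CN^{1-s}N^{r-s}$ for $0\le r\le s$.

On the support of $\hat u_\ini$ we have $\Omega_0-\Omega_\e=\frac12+O(N^{-1})$ and $\Omega_0\to\infty$. Hence, uniformly on this support,
\[
\int_0^1|\cos t\Omega_\e-\cos t\Omega_0|^2dt\to2\int_0^1\sin^2(t/4)\,dt>0.
\]
Since $\|u_\ini\|_{H^r}\simeq N^{r-s}$ and $N^{1-s}\to0$, the lower bound follows. \qed

\section{Proof of Theorem \ref{thm2}}

Equation \eqref{EP} is invariant under Galilean transformations and under $(n,\phi,\e)\mapsto(n/n_*,\phi-\ln n_*,\e/n_*)$. We may therefore assume $u_*=0$ and $n_*=1$, so that $\e=\mu^7$. Put $\tau=T-t$. In one dimension $Q=0$, and \eqref{EP} becomes
\begin{equation}\label{1d}
D_t\phi+u_x=G,\qquad D_tu+\phi_x=0,\qquad e^\phi G=\e(G_x-u_{xx}-u_x\phi_x)_x.
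\end{equation}
We write $f\in\cS^\gamma$ if
\[
\|\p_x^jf(t)\|\le C_j\tau^{\gamma+3/4-3j/2}\qquad\text{for all }j\ge0,\ 0\le t<T.
\]
In that case $\|\p_x^jf\|_{L^\infty}\le C_j\tau^{\gamma-3j/2}$. Consequently $\cS^\gamma\cS^{\gamma'}\subset\cS^{\gamma+\gamma'}$ and $\p_x\cS^\gamma\subset\cS^{\gamma-3/2}$. Also $\cS^\gamma\subset\cS^{\gamma'}$ for $\gamma'\le\gamma$.

\subsection{Estimates for the limit solution}

Let $\sU^0(\sigma,y)=\mu^{-1}U^0(t,x)$, with $(\sigma,y)$ as in \eqref{inner}.

\begin{lemma}\label{lem:euler}
The function $z=u^0-\phi^0$ is Lipschitz on $[0,T]\times\R$, and $U^0_x\in\cS^{-1}$. For small $\tau$, both $\|u^0_x\|_{L^\infty}$ and $\|\phi^0_x\|_{L^\infty}$ are at most $\frac{11}{10\tau}$. Moreover $|\p_y\sU^0|\le C|y|^{-2/3}$, and $\sU^0\to(\cB,\cB)$ locally uniformly in $\{\sigma<0\}$ as $\mu\to0$.
\end{lemma}

\begin{proof}
The functions $w=u^0+\phi^0$ and $z$ are transported with speeds $u^0+1$ and $u^0-1$. Thus $w\circ X=w_\ini$ and $z\circ X=2(X_t-1)-w_\ini$ are smooth in $(t,\xi)$. Their $\xi$-derivatives vanish outside a compact set, to which we restrict.

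Since $\p_t(z\circ X)=2z_x\circ X$, we have $z_x\circ X=X_{tt}$, so $z$ is Lipschitz. Differentiating $z\circ X$ in $\xi$ gives $2J_t=w_\ini'+X_{tt}J$. As $J(\cdot,\xi_*)$ starts at $1$ and vanishes at $T$, this linear equation cannot be homogeneous, so $w_\ini'(\xi_*)\ne0$. Hence $\alpha:=-J_t(T,\xi_*)>0$.

Put $\rho=\tau+(\xi-\xi_*)^2$. By (ND), $J\simeq\rho$ and $|\p_\xi^jJ|\le C_j\rho^{1-j/2}$. Since $\p_x=J^{-1}\p_\xi$, induction gives $|\p_x^jU^0|\le C_j\rho^{1/2-3j/2}$ for $j\ge1$. Therefore
\[
\|\p_x^jU^0\|^2\le C\int\rho^{2-3j}d\xi\le C\tau^{5/2-3j},
\]
that is, $U^0_x\in\cS^{-1}$. Next, $u_x^0\circ X=J_t/J$, and for $\xi$ near $\xi_*$
\[
J(t,\xi)\ge J(t,\xi)-J(T,\xi)=\tau|J_t(t,\xi)|(1+O(\tau)).
\]
This gives the bound for $u^0_x$, and that for $\phi^0_x=u^0_x-z_x$.

Taylor's formula gives $|X-x_*+\tau|\le C\rho^{3/2}$. Together with $|U_x^0|\le C\rho^{-1}$, this is the bound on $\p_y\sU^0$. For $\xi=\xi_*+\mu\zeta$ it also gives
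\[
y=-\alpha\sigma\zeta+\beta\alpha^3\zeta^3+O(\mu),\qquad\mu^{-1}u^0=-\alpha\zeta+O(\mu),\qquad\mu^{-1}z=O(\mu),
\]
locally uniformly in $(\sigma,\zeta)$. This proves the last claim.
\end{proof}

\subsection{Estimates before the breaking time}

We insert the formal series $U^0+\sum_{k\ge1}\e^kU_k$ and $\sum_{k\ge1}\e^kG_k$ into \eqref{1d}. The third equation determines $G_k$ from terms of lower order. Then $U_k=(\phi_k,u_k)$ solves
\begin{equation}\label{corr}
\p_tU_k+\begin{pmatrix}u^0&1\\1&u^0\end{pmatrix}\p_xU_k+u_k\p_xU^0=(G_k,0)-\sum_{0<l<k}u_l\p_xU_{k-l}.
\end{equation}
We take $u_k(0)=0$, and we choose $\phi_k(0)\in C_c^\infty$ so that $e^\phi-\e\phi_{xx}=e^{\phi_\ini}$ holds to all orders at $t=0$.

\begin{lemma}\label{lem:corr}
For $k\ge1$ we have $U_k\in\cS^{1/2-7k/2}$ and $G_k\in\cS^{-1/2-7k/2}$.
\end{lemma}

\begin{proof}
We argue by induction on $k$, with $\gamma=1/2-7k/2\le-3$. Multiplication by $e^{\pm\phi^0}$ preserves each class. By Lemma \ref{lem:euler} and the rules above, $G_k$ and the whole right side of \eqref{corr} lie in $\cS^{\gamma-1}$.

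Let $\nu_j=-\gamma-3/4+3j/2$, and suppose that $\|\p_x^iU_k\|\le C\tau^{-\nu_i}$ for $i<j$. Differentiate \eqref{corr} $j$ times. The terms containing $\p_x^iU_k$ with $i<j$ are $O(\tau^{-\nu_j-1})$ in $L^2$. The energy estimate therefore gives
\[
\frac d{dt}\|\p_x^jU_k\|\le\Big((j+\tfrac12)\|u^0_x\|_{L^\infty}+\|U^0_x\|_{L^\infty}\Big)\|\p_x^jU_k\|+C\tau^{-\nu_j-1}.
\]
For small $\tau$ the coefficient is at most $\frac{11}{10}(j+2)/\tau$, and
\[
\tfrac{11}{10}(j+2)<\tfrac94+\tfrac32j\le\nu_j.
\]
Gronwall's lemma yields $\|\p_x^jU_k\|\le C\tau^{-\nu_j}$.
\end{proof}

\begin{proposition}\label{prop:outer}
For each integer $s\ge2$ there are $K_0$ and $C$ such that, for small $\e$, the solution $U^\e$ exists for $\tau\ge K_0\mu^2$ and satisfies there
\[
\|\p_x^j(U^\e-U^0)\|\le C\e\,\tau^{-9/4-3j/2},\qquad0\le j\le s.
\]
\end{proposition}

\begin{proof}
Let $U^a=U^0+\sum_{k=1}^L\e^kU_k$, with $L$ to be chosen, and let $\kappa=\e\tau^{-7/2}$. The residual is
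\[
\mathcal R=\big(e^{\phi^a}G^a-\e(G^a_x-u^a_{xx}-u^a_x\phi^a_x)_x,\ \p_tu^a+u^au^a_x+\phi^a_x\big).
\]
By construction it vanishes to order $L+1$ at $\e=0$. By Lemma \ref{lem:corr}, for $\kappa\le1$ we have $\|\p_\e^{L+1}\p_x^j\mathcal R\|\le C_L\tau^{1/4-7(L+1)/2-3j/2}$. Taylor's formula gives
\begin{equation}\label{res}
\|\p_x^j\mathcal R\|\le C_L\kappa^{L+1}\tau^{1/4-3j/2}.
\end{equation}

Put $\tau_i=2^{-i}T$ and $\kappa_i=\e\tau_i^{-7/2}$. We consider those $i$ for which $\kappa_i\le\kappa_*$, where $\kappa_*=\kappa_*(L)$ is small. On the interval $\tau_{i+1}\le\tau\le\tau_i$, divide both $t$ and $x$ by $\tau_i^{3/2}$. This turns \eqref{EP} into the same equation with parameter $\kappa_i\tau_i^{1/2}\le1$, on a time interval of length $\frac12\tau_i^{-1/2}$, and it multiplies $G^a$ and $\mathcal R$ by $\tau_i^{3/2}$. In the new variables, Lemmas \ref{lem:euler} and \ref{lem:corr} and \eqref{res} give
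\[
\|U^a\|_{L^\infty}\le C,\qquad A_s^a\le C\tau_i^{1/2},\qquad\tn{\mathcal R}_s^*\le C_L\kappa_i^{L+1}\tau_i.
\]
Here $C$ does not depend on $L$, because the correctors contribute $O(C_L\kappa_*)$ relative to these bounds.

Let $V=U^\e-U^a$, and let $e_i$ be the value of $\tau_i^{-1/2}\tn V_s$ at $\tau=\tau_i$, in the $i$th variables. As long as $\tau_i^{-1/2}\tn V_s\le1$, the time integrals of $A$ and $A_s^a$ over the interval are bounded independently of $i$ and $L$. Corollary \ref{cor:stab} then gives
\[
\tau_i^{-1/2}\tn V_s\le C_0(e_i+C_L\kappa_i^{L+1}),\qquad e_{i+1}\le C_0(e_i+C_L\kappa_i^{L+1}).
\]
The constant $C_0$ includes the cost of the change of scale between consecutive intervals, and it is independent of $i$ and $L$.

Now fix $L$ with $2^{7(L+1)/2}\ge2C_0$. By Lemma \ref{lem:poi}, $e_0\le C'\kappa_0^{L+1}$ for some $C'\ge C_L$. Since $\kappa_{i+1}=2^{7/2}\kappa_i$, induction gives $e_i\le C'\kappa_i^{L+1}$. The continuity argument closes on each interval provided $2C_0C'\kappa_*^{L+1}<1$. In the original variables, $\|\p_x^jV\|\le C\kappa^{L+1}\tau^{5/4-3j/2}$. Adding the correctors proves the proposition.
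\end{proof}

\subsection{Estimates for the KdV equation}

\begin{lemma}\label{lem:kdv}
Let $\sigma_0<0<K$.

{\rm(a)} Let $\cV$ be a continuous solution of \eqref{KdV} on $[\sigma_0,\sigma_1]\times\R$, with $\sigma_1\le K$, $\cV_y\in L^\infty H^6$ and $\|(\cV-\cB)(\sigma_0)\|_{H^2}\le C_1$. Then $\|\cV_y\|_{H^1}$ is bounded by a constant depending only on $\sigma_0$, $K$, $\beta$ and $C_1$.

{\rm(b)} There is at most one continuous solution on $(-\infty,K]\times\R$ with $\cV_y\in L^\infty_{\rm loc}H^6$ and $\|\cV-\cB\|_{H^2}=O(|\sigma|^{-9/4})$ as $\sigma\to-\infty$.
\end{lemma}

\begin{proof}
(a) Choose a smooth function $b$ on $[\sigma_0,K]\times\R$ that equals the real root of $y=\sigma b-\beta b^3$ for large $|y|$. There $b_\sigma+bb_y=0$ and $|\p_y^jb|\le C_j|y|^{1/3-j}$. So $b_y$ and $f=b_\sigma+bb_y+\frac12b_{yyy}$ are bounded in every $H^j$. The difference $h=\cV-b$ solves
\begin{equation}\label{h}
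h_\sigma+hh_y+\tfrac12h_{yyy}=-(bh)_y-f.
\end{equation}
In particular $h_\sigma+\cV h_y+b_yh\in L^\infty L^2$. Integrating along the Lipschitz flow of $\cV$ shows that $h\in L^\infty L^2$, and hence $h\in L^\infty H^7$.

The left side of \eqref{h} has the classical conserved integrals
\[
I_0=\int h^2,\qquad I_1=\int3h_y^2-2h^3,\qquad I_2=\int9h_{yy}^2-30hh_y^2+5h^4.
\]
Let $E(h,h_y,h_{yy})$ be any of the three densities, and let $E_0,E_1,E_2$ be its partial derivatives. Since $\int b\,\p_yE=-\int b_yE$,
\[
\frac d{d\sigma}\int E=\int b_yE-\sum_{i=0}^2\int E_i\big([\p_y^i,b]h_y+\p_y^i(b_yh+f)\big).
\]
The integrations by parts are justified by cutoffs, because $b$ grows sublinearly. Only derivatives of $b$ appear on the right. Successively for $j=0,1,2$, the bound already obtained at lower order and the Gagliardo--Nirenberg inequality give
\[
|I_j'|\le C(1+\|h\|_{H^j}^2),\qquad\|h\|_{H^j}^2\le I_j+C.
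\]
Gronwall's lemma bounds $\|h\|_{H^2}$.

(b) By the proof of (a), the difference $g$ of two solutions lies in $L^\infty_{\rm loc}H^7$. With $\bar\cV$ their mean, $g_\sigma+(\bar\cV g)_y+\frac12g_{yyy}=0$, so $\frac d{d\sigma}\|g\|^2\le\|\bar\cV_y\|_{L^\infty}\|g\|^2$. Since $|\cB_y|\le1/|\sigma|$, we have $\|\bar\cV_y\|_{L^\infty}\le2/|\sigma|$ for large $-\sigma$. Integrating from $-K_1$ gives $\|g(\sigma)\|^2\le C_\sigma K_1^2K_1^{-9/2}$, which tends to zero as $K_1\to\infty$.
\end{proof}

\subsection{Estimates across the breaking time}

Fix $K>0$ and an integer $k\ge8$, and let $\sU=(\Phi,\su)=\mu^{-1}U^\e$ as a function of $(\sigma,y)$. Dividing $t$ and $x$ by $\mu^3$ turns $\e$ into $\mu$. Accordingly, norms are now taken in $y$, and triple norms with parameter $\mu$.

Proposition \ref{prop:outer} with $s=k+2$ and Lemma \ref{lem:euler} give $K_0\ge1$ such that, for $\sigma\le-K_0$,
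\begin{equation}\label{match}
\begin{aligned}
\|\p_y^j(\sU-\sU^0)\|&\le C|\sigma|^{-9/4-3j/2},&&0\le j\le k+2,\\
\|\p_y^j\sU^0\|&\le C|\sigma|^{5/4-3j/2},&&1\le j\le k+2.
\end{aligned}
\end{equation}
After enlarging $K_0$, for every $K_1>K_0$ and all sufficiently small $\mu$ we also have
\begin{equation}\label{lip}
\|\su_y\|_{L^\infty}\le2/|\sigma|\qquad\text{on }[-K_1,-K_0].
\end{equation}
Let $Y=\|U^\e\|_{L^\infty}+\tn{\p_y\sU}_k$. By \eqref{match}, $Y\le M_0$ for $\sigma\le-K_0$, with $M_0$ independent of $\mu$. Given $M>M_0$, let $\sigma_\mu\in(-K_0,K]$ be the last time up to which the solution exists with $Y\le M$. By Remark \ref{rem} the solution extends past $\sigma_\mu$, and either $\sigma_\mu=K$ or $Y(\sigma_\mu)=M$.

We work on $\sigma\le\sigma_\mu$. Constants $C_M$ may depend on $M$, $K$ and $k$, and $O(\mu)$ denotes a function with $H^1$ norm at most $C_M\mu$. Define
\[
\begin{gathered}
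\Gamma=\mu G,\qquad\eta=\mu^{-2}(\ln n^\e-\phi^\e)=\mu^{-2}\ln(1-\mu^2\Phi_{yy}/m),\\
W=\tfrac12(\su+\Phi)+\tfrac\mu4\eta,\qquad Z=\su-W.
\end{gathered}
\]
The small correction by $\eta$ decouples the two wave families.

\begin{lemma}\label{lem:eq}
For small $\mu$, the functions $\Gamma$, $\eta$, $W_y$, $Z_y$ are bounded in $H^{k-2}$ by $C_M$, and
\begin{align}
W_\sigma+\su W_y+\frac1{2m}W_{yyy}&=O(\mu),\label{W}\\
Z_\sigma+\Big(\su-\frac2\mu\Big)Z_y-\frac1{2m}Z_{yyy}&=O(\mu).\label{Z}
\end{align}
Moreover $\|U^\e\|_{L^\infty}\le C+C_M\mu$, with $C$ independent of $M$.
\end{lemma}

\begin{proof}
By \eqref{1d}, $(m-\mu\p_y^2)\Gamma=-\su_{yyy}-\mu(\su_y\Phi_y)_y$. Lemma \ref{lem:ell} bounds $\Gamma$ in $H^{k-2}$, and $\eta$ is bounded in $H^{k-1}$. Since $m_y=\mu m\Phi_y$, it follows that
\[
\Gamma=-m^{-1}\su_{yyy}+O(\mu),\qquad\eta_y=-m^{-1}\Phi_{yyy}+O(\mu).
\]
Let $\mathsf D=\p_\sigma+\su\p_y$ and $P=\mu^{-1}(\su-\Phi)_y=2\mu^{-1}Z_y+\frac12\eta_y$. The momentum equation, the continuity equation $D_t\ln n+u_x=0$ and the definition of $G$ read
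\[
\mathsf D\su=P,\qquad\mathsf D(\Phi+\mu\eta)=-P+\eta_y,\qquad\mathsf D\Phi=-P+\Gamma.
\]
Hence $\mathsf DW=\frac14(\eta_y+\Gamma)$ and $\mathsf DZ-2\mu^{-1}Z_y=\frac14(\eta_y-\Gamma)$. These give \eqref{W} and \eqref{Z}. Finally,
\begin{equation}\label{char}
\big(\p_t+(u^\e\pm1)\p_x\big)(u^\e\pm\phi^\e)=\pm G,\qquad|G|\le C_M\mu^{-1}.
\end{equation}
Integrating from $\sigma=-K_0$, over a time at most $(K+K_0)\mu^2$, proves the last bound.
\end{proof}

\begin{lemma}\label{lem:comp}
Fix $K_2\ge K_0$. Uniformly for $\sigma\in[-K_2,\sigma_\mu]$, the following hold as $\mu\to0$.

{\rm(a)} $\|Z_y\|\to0$.

{\rm(b)} $Z\to0$ locally uniformly in $y$, and $|W|+|\su|\le C_{M,K_2}\langle y\rangle^{1/2}$.

{\rm(c)} $\lim_{R\to\infty}\limsup_{\mu\to0}\sup_\sigma\int_{|y|>R}W_y^2=0$.
\end{lemma}

\begin{proof}
In each part we start at an earlier time $-K_1$ and let $K_1\to\infty$ last. By \eqref{lip},
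\begin{equation}\label{amp}
\exp\int_{-K_1}^{\sigma_\mu}\|\su_y\|_{L^\infty}d\sigma\le C_MK_1^2.
\end{equation}

(a) Differentiate \eqref{Z} and test with $Z_y$. The term with $2/\mu$ drops out, and the dispersive term contributes only $\int(\frac1{2m})_yZ_{yy}^2$, which is at most $C_M\mu$. Thus
\[
\frac d{d\sigma}\|Z_y\|^2\le\|\su_y\|_{L^\infty}\|Z_y\|^2+C_M\mu.
\]
The Euler invariant $z$ has $\|\p_y(\mu^{-1}z)\|=\mu^{1/2}\|z_x\|_{L^2_x}\le C\mu^{1/2}$. So \eqref{match} gives $\|Z_y(-K_1)\|\le CK_1^{-15/4}+C_M\mu^{1/2}$. By \eqref{amp}, $\limsup_\mu\sup_\sigma\|Z_y\|^2\le C_MK_1^{-11/2}$, and we let $K_1\to\infty$.

(b) By (a) and interpolation, $\|Z_{yyy}\|_{L^\infty}\to0$ uniformly on $[-K_1,\sigma_\mu]$. Follow the characteristic of \eqref{Z} from a bounded set of $y$ back to $\sigma=-K_1$. Its speed is at most $C_M/\mu$. In the variables $(t,x)$, its foot therefore lies within $C_{M,K_1}\mu^2$ of $(T,x_*)$. Since $z$ is Lipschitz and vanishes at $(T,x_*)$, \eqref{match} gives $|Z|\le CK_1^{-3}+C_{M,K_1}\mu$ at the foot. Hence $\limsup|Z|\le CK_1^{-3}$, which proves the first claim.

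By \eqref{W}, $|W_\sigma|\le C_M(1+|W|+|Z|)$. Also $W(-K_2,0)$ is bounded, by \eqref{match} and Lemma \ref{lem:euler}. So $W(\sigma,0)$ is bounded, and the second claim follows from $\|W_y\|+\|\su_y\|\le C_M$.

(c) Let $\chi_R=\chi(y/R)$, where $0\le\chi\le1$ is smooth, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For $p=W_y$, \eqref{W} gives
\[
\frac d{d\sigma}\int\chi_Rp^2\le\int(\su\chi_R'-\su_y\chi_R)p^2+\int\frac{\chi_R'}m\,pp_{yy}-\frac12\int\Big(\frac{\chi_R}m\Big)_yp_y^2+C_M\mu.
\]
By (b), the right side is at most $\|\su_y\|_{L^\infty}\int\chi_Rp^2+C_{M,K_1}(R^{-1/2}+\mu)$. At $\sigma=-K_1$, Lemma \ref{lem:euler} and \eqref{match} give
\[
\int\chi_Rp^2\le C(R^{-1/3}+K_1^{-15/2})+C_M\mu^2.
\]
By \eqref{amp}, the double limit is at most $C_MK_1^{-11/2}$. Let $K_1\to\infty$.
\end{proof}

\begin{proposition}\label{prop:inner}
For a suitable $M$, we have $\sigma_\mu=K$ for all small $\mu$. Moreover $\su$ and $\Phi$ converge locally uniformly on $(-\infty,K]\times\R$ to a solution $\cV$ of \eqref{KdV}, with $\cV_y\in L^\infty H^k$ and
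\begin{equation}\label{match2}
\|\p_y^j(\cV-\cB)\|\le C|\sigma|^{-9/4-3j/2}\qquad(\sigma\le-K_0,\ 0\le j\le k).
\end{equation}
\end{proposition}

\begin{proof}
Let $M>M_0$ be arbitrary for now, and extend $W$ past $\sigma_\mu$ by its value at $\sigma_\mu$. By \eqref{W} and Lemma \ref{lem:comp}(b), the functions $W$ are locally bounded and locally Lipschitz, uniformly in $\mu$. Any sequence $\mu\to0$ thus has a subsequence along which $\sigma_\mu\to\sigma_1$ and $W\to\cV$ locally uniformly.

By Lemmas \ref{lem:eq} and \ref{lem:comp}(b), $\su$ and $\Phi$ have the same limit, and $m\to1$ locally. Hence $\cV$ solves \eqref{KdV} on $(-\infty,\sigma_1]$, and $\cV_y\in L^\infty H^k$. The bound \eqref{match2} follows from \eqref{match} and Lemma \ref{lem:euler}, with a constant independent of $M$. By Lemma \ref{lem:kdv}(a), $\|\cV_y\|_{H^1}\le M_1$ on $[-K_0,\sigma_1]$, where $M_1$ is independent of $M$ and of the subsequence.

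By Lemma \ref{lem:comp}(a),(c) and interpolation, $W_y\to\cV_y$ and $Z_y\to0$ in $H^1(\R)$, uniformly on $[-K_0,\sigma_\mu]$. Since the sequence was arbitrary, for all $\mu$ below a threshold depending on $M$ we have
\[
\tn{\p_y\sU}_1\le2M_1+1\qquad\text{on }[-K_0,\sigma_\mu].
\]
Now apply \eqref{tame} in the variables $(t,x)/\mu^3$. For small $\mu$, \eqref{B} holds with $B$ independent of $M$, by the last statement of Lemma \ref{lem:eq}. In these variables $\int A=\int\tn{\p_y\sU}_{s-1}\,d\sigma$. Using \eqref{tame} successively with $s=2,3,\dots,k$, we find $Y\le M_2$ on $[-K_0,\sigma_\mu]$, with $M_2$ independent of $M$. The choice $M>\max\{M_0,M_2\}$ forces $\sigma_\mu=K$. By Lemma \ref{lem:kdv}(b) the limit is unique, so the whole family converges.
\end{proof}

\subsection{End of proof of Theorem \ref{thm2}}

Proposition \ref{prop:inner} gives $T^\e>T+K\mu^2$ for every $K$ and all small $\e$, which is (i). By Lemma \ref{lem:kdv}(b), the limits obtained for different $K$ and $k$ agree. Since $\mu^{-1}\ln n^\e=\Phi+\mu\eta$, this proves (iii), apart from \eqref{PI2}.

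\emph{Proof of (ii).} For $\tau\ge K_0\mu^2$, Proposition \ref{prop:outer} gives $|U^\e-U^0|\le C\e\tau^{-3}\le C\mu$. For $0<\tau\le K_0\mu^2$, the functions $f_\pm=(u^\e-u^0)\pm(\phi^\e-\phi^0)$ satisfy, by \eqref{char},
\[
\big(\p_t+(u^0\pm1)\p_x\big)f_\pm=\pm G-\tfrac12(f_++f_-)\,\p_x(u^\e\pm\phi^\e).
\]
Here $|G|\le C\mu^{-1}$ and $|\p_xU^\e|\le C\mu^{-2}$. Gronwall's lemma gives $|f_\pm|\le C\mu$, and this extends to $t=T$ by continuity. Also $|n^\e-e^{\phi^\e}|=\e|\phi^\e_{xx}|\le C\mu^2$ on $[0,T]$. This proves the upper bound.

For the lower bound, note that $\cB$ solves $\cB_\sigma+\cB\cB_y=0$ and that $\cB_{yyy}\not\equiv0$. So $\cV\ne\cB$ at some point with $\sigma<0$. At that point $\mu^{-1}(u^\e-u^0)\to\cV-\cB\ne0$.

\emph{Proof of \eqref{PI2}.} Let $S$ be the left side of \eqref{PI2} minus the right side. The expression multiplying $\beta$ is the variational derivative of the conserved integral $I_2/20$, evaluated at $\cV$. It is therefore annihilated by $\p_\sigma+\cV\p_y+\frac12\p_y^3$, as one can also check directly. The same is true of $y-\sigma\cV$. Thus
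\[
S_\sigma+\cV S_y+\tfrac12S_{yyy}=0.
\]
Fix $K$. We claim that
\begin{equation}\label{S}
\|\langle y\rangle^{-2/3}\p_y^jS\|\le C\langle\sigma\rangle^{-5/4-3j/2}\qquad(\sigma\le K,\ j=0,2).
\end{equation}
For $\sigma\le-K_0$, expand $S$ around $\cB$. The terms $y-\sigma\cB+\beta\cB^3$ cancel. The others are estimated by \eqref{match2}, $|\cB|\le C|y|^{1/3}$ and $\|\p_y^j\cB\|=C_j|\sigma|^{5/4-3j/2}$ for $j\ge1$. For bounded $\sigma$, expand instead around the function $b$ of Lemma \ref{lem:kdv}.

Let $\varrho=\langle\delta y\rangle^{-4/3}$ with $\delta>0$ small, and let $\Xi=\|\varrho^{1/2}S\|$. Integration by parts gives
\[
\frac d{d\sigma}\Xi^2=\int\big((\varrho\cV)_y-\tfrac14\varrho'''\big)S^2+\frac32\int\varrho'SS_{yy}.
\]
We have $|\varrho'''|\le C\delta^3\varrho$, $|\varrho'|\le C\delta^{1/3}\varrho^{1/2}\langle y\rangle^{-2/3}$ and $|y\varrho'|\le\frac43\varrho$. For $\sigma<0$ we have $\cB_y<0$ and $|\cB|\le|y|/|\sigma|$. Together with \eqref{match2}, these give
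\[
(\varrho\cV)_y\le\Big(\frac4{3\langle\sigma\rangle}+\frac C{\langle\sigma\rangle^3}\Big)\varrho\qquad(\sigma\le K).
\]
By \eqref{S}, it follows that
\[
\Xi'\le\Big(\frac2{3\langle\sigma\rangle}+\frac C{\langle\sigma\rangle^3}+C\delta^3\Big)\Xi+C\delta^{1/3}\langle\sigma\rangle^{-17/4},\qquad\Xi(-\delta^{-2})\le C\delta^{-2/3}\delta^{5/2}.
\]
Integrating from $\sigma=-\delta^{-2}$, we obtain $\Xi(\sigma)\le C(\delta^{1/2}+\delta^{1/3})$ for each fixed $\sigma\le K$. Letting $\delta\to0$ shows that $S=0$. \qed

\appendix
\section{Product and commutator estimates}

The following inequalities are standard; see \cite{KP} and \cite[Appendix B]{Lan}.

\begin{lemma}\label{lem:A}
Let $s>d/2+1$. Then
\begin{align}
\|fg\|_{H^r}&\le C\|f\|_{H^{s-1}}\|g\|_{H^r},&&0\le r\le s-1,\label{A1}\\
\|fg\|_{H^r}&\le C(\|f\|_{L^\infty}+\|\nabla f\|_{H^{s-1}})\|g\|_{H^r},&&|r|\le s,\label{A2}\\
\|[\Lambda^r,f]g\|&\le C\|\nabla f\|_{H^{s-1}}\|g\|_{H^{r-1}},&&0\le r\le s,\label{A3}\\
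\|fg\|_{H^r}&\le C(\|f\|_{L^\infty}\|g\|_{H^r}+\|\nabla f\|_{H^{r-1}}\|g\|_{L^\infty}),&&r\ge1.\label{A4}
\end{align}
Moreover $\|\nabla e^f\|_{H^{s-1}}\le C(\|f\|_{L^\infty})\|\nabla f\|_{H^{s-1}}$.
\end{lemma}

\end{document}
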